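\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\vv}{\mathsf v}
\newcommand{\Tr}{\operatorname{Trace}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\li}{\operatorname{li}_2}
\newcommand{\PGL}{\mathrm{PGL}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The top of the spectrum of quantum intertwiners]{Quantum invariants of surface diffeomorphisms:\\ the top of the spectrum, in every rank}
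\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bonahon, Wong and Yang conjectured that the trace of the quantum intertwiner of a pseudo-Anosov diffeomorphism grows at a rate given by the volume of its mapping torus. We determine the limit of the individual leading eigenvalues of this intertwiner, and of its $\PGL_d$ analogue for every $d$, when the mapping torus is layered by regular ideal tetrahedra. The volume gives their common growth rate, the classical dynamics at the hyperbolic character gives their spacing, and the remaining data enter only through a matrix of bounded size. It follows that the Volume Conjecture holds, in every rank, for a set of powers of the diffeomorphism with bounded gaps.
\end{abstract}

In \cite{BWY1}, Bonahon, Wong and Yang associate a matrix $\Lambda_n$ to a pseudo-Anosov diffeomorphism $\phi$, a $\phi$--invariant $\mathrm{SL}_2(\C)$--character and the root of unity $\E^{2\pi\I/n}$. They conjecture that its trace grows like $\E^{\frac n{4\pi}\vol(M_\phi)}$, where $M_\phi$ is the mapping torus. In \cite{BWY2} they prove this for the monodromy of the figure-eight knot, where the trace happens to split as a product of two single sums. That argument does not say which property of the operator $\Lambda_n$ causes the growth, or whether the phenomenon is particular to $\mathrm{SL}_2$.

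This article answers both questions when $M_\phi$ has a layered triangulation by regular ideal tetrahedra. Such diffeomorphisms exist on every punctured surface of positive genus, and every closed oriented $3$--manifold contains a fibered link with such a monodromy. We work with the quantum higher Teichm\"uller spaces of Fock and Goncharov, for $\PGL_d$ with $d$ arbitrary, and we do not evaluate any state sum. We show instead that the rescaled operator $\Lambda_n$ converges, along subsequences, to the tensor product of a Gaussian operator and an invertible matrix of bounded size. Its largest eigenvalues therefore form finitely many geometric ladders (Theorem~\ref{thm:main}). The asymptotics of the traces of all its powers follow.

Previous work on the conjecture concerns traces in the case $d=2$. Besides \cite{BWY2}, Pandey \cite{Pan} treats diffeomorphisms of the four-puncture sphere under a large volume hypothesis. Pandey and Wong \cite{PW} allow cone angles in the figure-eight case, and Baseilhac and Ben Aribi \cite{BBA} study the quantum hyperbolic invariants of the same manifold. Garoufalidis and Yu \cite{GY1,GY2} relate the trace to $1$--loop invariants and to quantum hyperbolic invariants, and they derive conjectural expansions from quantum modularity. We know of no earlier determination of the leading eigenvalues, even for the figure-eight knot, nor of trace asymptotics for $d>2$.

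The method adapts the harmonic approximation of semiclassical analysis \cite{Sim}, the oscillator semigroup \cite{How} and collectively compact convergence \cite{Ans}. The matrix of bounded size is an operator version of the factor at a dual root of unity that appears in \cite{GK,GY1}.

The result falls short of the full conjecture in two ways. The regularity hypothesis is essential to the proof, so neither arbitrary pseudo-Anosov diffeomorphisms nor closed surfaces are covered. Also, for a given power of $\phi$, the leading coefficient is the trace of a finite matrix, and we prove that it is nonzero only for a set of powers with bounded gaps.

\section{The Volume Conjecture in higher rank}
\label{sect:conj}

Let $S$ be an oriented surface of finite type with at least one puncture, let $\phi\colon S\to S$ be an orientation-preserving pseudo-Anosov diffeomorphism, and fix $d\geq2$. Set
$$
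\vv=\tfrac{d^3-d}6\,\vol(M_\phi).
$$
This is the volume of the representation obtained by composing the hyperbolic holonomy of $M_\phi$ with the irreducible representation $\PGL_2(\C)\to\PGL_d(\C)$; see \cite{GTZ}.

A $\phi$--invariant framed $\PGL_d(\C)$--character, $\phi$--invariant puncture weights and the root of unity $q=\E^{2\pi\I/n}$ determine an intertwiner $\Lambda_n$, normalized by $|\det\Lambda_n|=1$. We recall its construction in \S\ref{sect:intertwiner}. The intertwiner of $\phi^k$ for the same data is $\Lambda_n^k$.

\begin{con}
\label{con}
$\displaystyle\lim_{n\to\infty}\frac1n\log\left|\Tr\Lambda_n\right|=\frac{\vv}{4\pi}$.
\end{con}

For $d=2$ this is the conjecture of \cite{BWY1}, and for $d>2$ it is the natural extension.

A \emph{sweep} for $\phi$ is a sequence of flips of ideal triangulations leading from some $\tau$ to $\phi(\tau)$ and defining a layered triangulation of $M_\phi$, with one tetrahedron per flip. We assume that no self-folded triangle occurs. Call $\phi$ \emph{regular} if it has a sweep for which every edge of the layered triangulation has degree $6$. The complete hyperbolic metric is then obtained by making each tetrahedron regular ideal, of volume $v_3=1.0149\ldots$.

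The diffeomorphism $LR=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of the one-puncture torus is regular. So is every lift of a power of $LR$ to a finite cover, and such covers realize all punctured surfaces of positive genus. The figure-eight knot is universal \cite{HLM}. Hence every closed oriented $3$--manifold contains a link whose complement covers that of the figure-eight knot, and this link is fibered with regular monodromy.

For regular $\phi$, we will see that the eigenvalues of $\E^{-n\vv/4\pi}\Lambda_n$ converge along subsequences to the numbers
$$
\nu\,\lambda_1^{-k_1}\lambda_2^{-k_2}\cdots\lambda_r^{-k_r},\qquad k_i\geq0 .
$$
Here the $\lambda_i$ are the expanding eigenvalues of the differential of $\phi$ at the hyperbolic character, and $\nu$ runs over the eigenvalues of a matrix whose size depends only on $S$ and $d$.

\section{The intertwiner as a product of quantum dilogarithms}
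\label{sect:intertwiner}

\subsection{The classical loop}

We use the following facts from \cite{FG1,FG2}. A triangulation of $S$ determines a lattice $\Gamma$ with a basis and a skew-symmetric integral form $\epsilon$. The basis has $d-1$ elements on each edge and $\binom{d-1}2$ in each triangle. The torus $\mathrm{Hom}(\Gamma,\C^*)$ is a chart on the space of framed $\PGL_d(\C)$--local systems, and we write $x^a$ for the value of $x$ at $a\in\Gamma$.

The kernel $K$ of $\epsilon$ is rationally spanned by $d-1$ vectors for each puncture, whose monomials are the ratios of consecutive eigenvalues of the peripheral holonomy. Each of these monomials is a product of triangle coordinates and of one coordinate for each edge end at the puncture.

A flip is a composition of $(d^3-d)/6$ mutations, in which every basis element interior to the flipped quadrilateral is mutated at least once. The mutation at a basis element $c$ replaces $c$ by $-c$, adds multiples of $c$ to the other basis elements, and acts on the torus by
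$$
\mu_c(x)^a=x^a(1+x^c)^{\epsilon(a,c)} .
$$
A sweep therefore gives vectors $c_1,\dots,c_T\in\Gamma$, the successively mutated basis elements. It also gives an automorphism $\gamma$ of $(\Gamma,\epsilon)$, which carries the initial basis to the final one according to $\phi$. A \emph{periodic orbit} is a sequence $x_0,\dots,x_T$ such that
$$
x_{t-1}^{c_t}\neq-1,\qquad x_t=\mu_{c_t}(x_{t-1}),\qquad x_T^{\gamma a}=x_0^a\quad\text{for all }a\in\Gamma .
$$
It represents a $\phi$--invariant framed character. For $d=2$, these are the periodic edge weight systems of \cite{BWY1,BWY2}.

From now on, $\phi$ is regular and the sweep is as in the definition of regularity. Set $\omega=\E^{-2\pi\I/3}$.

\begin{lem}
\label{lem:geometry}
\begin{enumerate}
\item $Tv_3=\vv$.
\item For some $k_0$, the vectors $\gamma^ic_t$ with $0\leq i<k_0$ and $1\leq t\leq T$ span $\Gamma$.
\item There is a periodic orbit $p_0,\dots,p_T$ such that each $p_t$ takes values in the unit circle and is trivial on $K$, and such that $p_{t-1}^{c_t}=\omega$ for every $t$. It represents the hyperbolic character or its complex conjugate.
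\end{enumerate}
\end{lem}

\begin{proof}
The first statement is a count of mutations.

The $\gamma^ic_t$ are the vectors mutated in the iterated sweep. Every edge is eventually flipped, so every basis element is eventually mutated. Until its first mutation, a basis element changes only by multiples of vectors that were already mutated. This proves (2).

For (3), compose the hyperbolic holonomy and its framing with the irreducible representation. The triangle coordinates of the resulting point are $1$, and its coordinates on an edge $e$ all equal the shear-bend coordinate of $e$ \cite{FG1}. During the flip of $e$, every mutated coordinate is also equal to this shear-bend coordinate \cite{DGG,GTZ}. The tetrahedra are regular and coherently oriented, so the mutated coordinates all equal $\omega$ or all equal $\bar\omega$. In the second case, take complex conjugates.

The shear-bend coordinate of an edge $e$ of $\tau$ is $\E^{\I\theta_e}$. Here, up to a global sign, $\theta_e$ is $\pi$ minus the sum of the dihedral angles below $e$. The sum of the $\theta_e$ around a puncture is the total turning of an essential simple closed curve in a Euclidean cusp cross-section, so it is $0$. The linear form $\theta\colon\Gamma\to\R$ equal to $\theta_e$ on the edge elements and to $0$ on the triangle elements therefore vanishes on $K$, and $p_0=\E^{\I\theta}$. Finally $1+\omega=\E^{-\pi\I/3}$, so
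\begin{equation}
\label{eqn:p}
p_t^a=p_{t-1}^a\,\E^{-\frac{\pi\I}3\epsilon(a,c_t)} ,
\end{equation}
and all the $p_t$ are unitary and trivial on $K$.
\end{proof}

\subsection{Quantization}

Choose a basis $a_1,b_1,\dots,a_r,b_r$ of $\Gamma/K$ in which the only nonzero pairings are $\epsilon(a_i,b_i)=m_i>0$, and set
$$
D=\prod_{i=1}^r2m_i .
$$
No $c_t$ lies in $K$, because $p_{t-1}^{c_t}\neq1$. We only consider integers $n$ that are prime to $D$ and such that each $c_t$ has order $n$ in $\Gamma/(K+n\Gamma)$. This excludes the multiples of finitely many primes. For $d=2$ it allows every odd $n$, since the $m_i$ are then $1$ or $2$ \cite{BL} and each $c_t$ pairs with some basis element to $\pm1$ or $\pm2$.

The quantum torus is spanned by elements $X^a$ with $X^aX^b=q^{\epsilon(a,b)}X^{a+b}$. It has an irreducible unitary representation $X^a\mapsto W(a)$ on $\V_n=\ell^2\big((\Z/n)^r\big)$, trivial on $K+n\Gamma$, where
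$$
W(a_i)f(j)=q^{j_i}f(j),\qquad W(b_i)f(j)=f(j-2m_i\mathbf e_i).
$$
The quantum mutation at $c$ is the automorphism of the fraction algebra such that
$$
\mu_c^q(X^a)=X^a\prod_{k=1}^{\epsilon(a,c)}\big(1+q^{1-2k}X^c\big)\qquad\text{when }\epsilon(a,c)\geq0 .
$$
The opposite convention for $q$ only conjugates all matrices.

Fix any periodic orbit $x_0,\dots,x_T$. It need not be related to the orbit of Lemma~\ref{lem:geometry}. Fix also a homomorphism $\xi_0\colon\Gamma\to\C$ such that $\E^{\xi_0(a)}=x_0^a$ and whose restriction to $K$ is $\gamma$--invariant. This restriction records the puncture weights. For the orbit $(p_t)$, one can take $\xi_0=\I\theta$.

Choose $\beta_t$ with $\E^{\beta_t}=1+x_{t-1}^{c_t}$, and define
$$
\xi_t(a)=\xi_{t-1}(a)+\epsilon(a,c_t)\beta_t,\qquad \rho_t(X^a)=\E^{\xi_t(a)/n}\,W(a).
$$
Let $\psi_t$ be the operator that acts on the $q^j$--eigenspace of $W(c_t)$ by the scalar $\psi(j)$, where $\psi\colon\Z/n\to\C^*$ satisfies
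\begin{equation}
\label{eqn:psi}
\psi(j-2)=\E^{-\beta/n}\big(1+\E^{\xi/n}q^{j-1}\big)\psi(j),\qquad\prod_j|\psi(j)|=1 ,
\end{equation}
for $\xi=\xi_{t-1}(c_t)$ and $\beta=\beta_t$. This is the discrete quantum dilogarithm of \cite{FK}. The commutation relations give $\rho_{t-1}\circ\mu_{c_t}^q=\psi_t\,\rho_t\,\psi_t^{-1}$. The eigenspaces of $W(c_t)$ have equal dimensions, so $|\det\psi_t|=1$.

By periodicity, $\xi_T(\gamma a)-\xi_0(a)=2\pi\I\,\eta(a)$ for a homomorphism $\eta\colon\Gamma\to\Z$ that vanishes on $K$. There is consequently a unitary operator $G$ such that
\begin{equation}
\label{eqn:G}
G\,W(a)\,G^{-1}=q^{\eta(a)}W(\gamma a).
\end{equation}
The intertwiner is
$$
\Lambda_n=\psi_1\psi_2\cdots\psi_T\,G .
$$
It satisfies $\rho_0\big(\mu^q_{c_1}\cdots\mu^q_{c_T}(X^{\gamma a})\big)=\Lambda_n\,\rho_0(X^a)\,\Lambda_n^{-1}$ and $|\det\Lambda_n|=1$, which determines it up to a scalar of modulus $1$. For $d=2$ it is the intertwiner of Bonahon and Liu \cite{BL}, which computes the skein algebra intertwiner of the conjecture by \cite[\S3]{BWY1}.

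Below, constants may depend on all the data that we have fixed, but not on $n$.

\section{Asymptotics of a single quantum dilogarithm}
\label{sect:dilog}

Fix $\xi,\beta\in\C$ with $\E^\beta=1+\E^\xi$, and let $\psi$ satisfy (\ref{eqn:psi}). Set $\widehat\psi=\E^{-nv_3/4\pi}\psi$, $j_n=\lfloor-n/3\rfloor$, and
$$
g(y)=\exp\left(-\tfrac\pi2\,\E^{\pi\I/6}\,y^2\right).
$$

\begin{lem}
\label{lem:dilog}
There is $\sigma>0$ such that, for $|j-j_n|<n/2$,
$$
\widehat\psi(j)=\alpha_n\,\E^{\pi\I j/6}\left(\frac{1+\kappa}2+\frac{1-\kappa}2(-1)^j\right)g_n\!\left(\frac{j-j_n}{\sqrt n}\right)+O(\E^{-\sigma n}).
$$
Here $|\alpha_n|$ is bounded away from $0$ and $\infty$, and $\kappa\neq0$ depends only on $n$ modulo $4$. The functions $g_n$ are supported in $|y|\leq\sqrt n/10$ and converge to $g$ in the Schwartz space.
\end{lem}

\begin{proof}
We use Faddeev's quantum dilogarithm \cite{Fad}, normalized as in \cite[\S3.1]{BWY2} with $\hbar=2/n$. It is a meromorphic function $\Li$ with
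$$
\Li\left(z-\tfrac{2\pi}n\right)=\big(1-\E^{2\I z-2\pi\I/n}\big)\Li(z),\qquad \Li(z+\pi)=\frac{\Li(z)}{1+\E^{\I nz}} ,
$$
and its zeros and poles satisfy $\E^{2\I nz}=1$. Moreover
\begin{equation}
\label{eqn:Li}
\Li(z)=\exp\left(\tfrac n{4\pi\I}\li(\E^{2\I z})+O(\tfrac1n)\right)
\end{equation}
uniformly on compact subsets of the strip $0<\operatorname{Re}z<\pi$. For real $z$, the imaginary part of $\li(\E^{2\I z})$ is $2\mathcal L(z)$, where $\mathcal L$ is the Lobachevsky function. On $[0,\pi]$, this function attains its maximum $v_3/2$ only at $\pi/6$.

Put $F(z)=\Li(z)\E^{z\beta/2\pi}$ and $z_j=\frac\pi2+\frac\xi{2\I n}+\frac{\pi j}n$. By the first functional equation, there is a constant $C_n$ such that $\psi(j)=C_nF(z_j)$ for all even $j$. For odd $j$, the second equation gives
$$
\psi(j)=\psi(j+n)=C_n\,\kappa\,F(z_j),\qquad\text{with }\kappa=\frac{\E^{\beta/2}}{1-\I^n\E^{\xi/2}} .
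$$
The number $\kappa$ is finite and nonzero because $\E^\xi\neq-1$.

The product of the ratios $\psi(j)/\psi(0)$ over $\Z/n$ is the quantity $D^q(q\E^{\xi/n})$ of \cite[\S4]{BWY2}. It is proved there that $|D^q(q\E^{\xi/n})|^{1/n}$ has a finite positive limit along each odd class modulo $4$. So $|\psi(0)|$ is bounded away from $0$ and $\infty$. The same holds for $|F(z_0)|$, by (\ref{eqn:Li}) and $\mathcal L(\pi/2)=0$, and therefore for $|C_n|$.

Let $\delta>0$ be small. If $\delta\leq\operatorname{Re}z_j\leq\pi-\delta$, then $|\psi(j)|$ is comparable to $\E^{n\mathcal L(\operatorname{Re}z_j)/2\pi}$. If $|\operatorname{Re}z_j|\leq\delta$, the factor in (\ref{eqn:psi}) has modulus less than $1$, so $|\psi(j)|=O(\E^{n\mathcal L(\delta)/2\pi})$. Thus $\widehat\psi$ is exponentially small outside any fixed neighborhood of $z=\pi/6$.

Finally, $z_{j_n}=\frac\pi6+O(\frac1n)$. At $\frac\pi6$, the first two derivatives of $\li(\E^{2\I z})$ are $-2\pi/3$ and $-4\E^{2\pi\I/3}$. For complex $y$ with $|y|\leq\delta\sqrt n$, we obtain
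$$
\frac{F(z_{j_n}+\pi y/\sqrt n)}{F(z_{j_n})}=\E^{\pi\I y\sqrt n/6}\,g(y)\,\exp O\!\left(\frac{1+|y|^3}{\sqrt n}\right).
$$
Define $g_n(y)$ as the product of the last two factors and of a smooth cutoff $\chi(y/\sqrt n)$, where $\chi=1$ near $0$ and $\chi$ is supported in $[-\delta/2,\delta/2]$. Cauchy's estimates give the convergence of $g_n$ in the Schwartz space.
\end{proof}

\begin{cor}
\label{cor:fourier}
Write $\widehat\psi(j)=\sum_{l\in\Z/n}f_l\,q^{lj}$, and let $d_l$ be the distance from $l$ to $\frac n{12}+\frac n2\Z$. For every $M$, the sums $\sum_l|f_l|\,(1+d_l/\sqrt n)^M$ are bounded.
\end{cor}

\begin{proof}
Repeated summation by parts in Lemma~\ref{lem:dilog} gives
$$
|f_l|\leq C_M\,n^{-1/2}(1+d_l/\sqrt n)^{-M-2}+O(\E^{-\sigma n}).\qedhere
$$
\end{proof}

\section{The limit of the representation near a point}
\label{sect:local}

\subsection{The limit space}

Let $p$ be a unitary character of $\Gamma/K$. We describe the vectors of $\V_n$ on which each $W(a)$ is close to the scalar $p^a$.

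Let $E_p$ be the space of functions $u\colon\Z^r\to\C$ with $u(j-2m_i\mathbf e_i)=p^{b_i}u(j)$ for all $i$, equipped with the mean square norm. It has dimension $D$. Set
$$
\HH_p=L^2(\R^r)\otimes E_p .
$$
Choose $j^p\in\Z^r$, depending on $n$, such that $q^{j^p_i}=p^{a_i}+O(\frac1n)$. For $F\in C_c^\infty(\R^r)$, $u\in E_p$ and $n$ large, define $J_n(F\otimes u)\in\V_n$ by
$$
J_n(F\otimes u)(j^p+j)=n^{-r/4}F(j/\sqrt n)\,u(j),\qquad |j_i|<n/2 .
$$
By Riemann sums, $J_n$ preserves inner products in the limit.

We say that $w_n\in\V_n$ \emph{converges} to $w\in\HH_p$ if, for every $\delta>0$, there is $w'\in C_c^\infty\otimes E_p$ with $\|w-w'\|<\delta$ and $\limsup\|w_n-J_nw'\|<\delta$. Operators $U_n$ \emph{converge} to $U\colon\HH_p\to\HH_{p'}$ if they are uniformly bounded and if $w_n\to w$ implies $U_nw_n\to Uw$. Limits of products are then products of limits.

The distance to $p$ is measured by the positive operators
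$$
N_p(a)=\sqrt n\,\big|W(a)-p^a\big| .
$$
The Weyl relations give
\begin{equation}
\label{eqn:triangle}
\|N_p(a\pm b)w\|\leq\|N_p(a)w\|+\|N_p(b)w\|+C\|w\| .
\end{equation}
A bounded sequence $w_n$ is \emph{concentrated at $p$} if $\|N_p(a)w_n\|$ is bounded for every $a\in\Gamma$. By (\ref{eqn:triangle}), it suffices to check this on a spanning set. The sequences $J_n(F\otimes u)$ are examples.

\begin{lem}
\label{lem:compact}
\begin{enumerate}
\item Every sequence concentrated at $p$ has a subsequence that converges in $\HH_p$.
\item Let $R\geq1$ and let $Z\subset\V_n$ be a subspace. If $\|N_p(a)w\|\leq R\|w\|$ for all $w\in Z$ and all $a\in\{a_i,b_i\}$, then $\dim Z\leq CR^{2r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be a unit vector satisfying the inequalities of (2), considered as a function of $j$ after translation by $j^p$. The inequalities for the $a_i$ show that the part of $w$ outside the cube $|j_i|\leq R\sqrt n/\delta$ has norm at most $C\delta$. Those for the $b_i$ show that
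$$
\big\|W(hb_i)w-p^{hb_i}w\big\|\leq|h|R/\sqrt n\qquad\text{for all }h\in\Z .
$$
Cover the cube by small cubes of side comparable to $\delta\sqrt n/R$. Averaging the last inequality over $h$ shows that $w$ is within $C\delta$ of a function that coincides with an element of $E_p$ on each small cube, and vanishes elsewhere. Such functions form a space of dimension at most $C(R/\delta)^{2r}$.

For a small fixed $\delta$, the orthogonal projection of $Z$ to this space is injective, and (2) follows. (If the small cubes would have side less than $2\max m_i$, then (2) already follows from $\dim\V_n=n^r$.) For fixed $R$ and $\delta$, bounded sequences of such piecewise functions have convergent subsequences. Letting $\delta\to0$ and using a diagonal argument proves (1).
\end{proof}

\subsection{Two families of limit operators}

Define operators $Y(a)$ on $L^2(\R^r)$, linearly in $a\in(\Gamma/K)\otimes\C$, by $Y(a_i)=y_i$ and $Y(b_i)=\frac{\I m_i}\pi\frac\partial{\partial y_i}$. They satisfy
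\begin{equation}
\label{eqn:CCR}
[Y(a),Y(b)]=-\tfrac\I\pi\,\epsilon(a,b).
\end{equation}
If $a\in\Gamma$, and if the integers $h_n$ are such that $h_n/\sqrt n\to s$, then
\begin{equation}
\label{eqn:weyl}
p^{-h_na}\,W(h_na)\longrightarrow\E^{2\pi\I sY(a)}\otimes1\qquad\text{on }\HH_p .
\end{equation}
For $a=a_i$ and $a=b_i$ this is read off from the definition of $J_n$. The general case follows from the Weyl relations.

The second family acts on the factor $E_p$. Let $\NN_p$ be the group generated by the scalars of modulus $1$, the translations $u(j)\mapsto u(j-\mathbf e_i)$, and the multiplications by $\E^{\pi\I j_i/m_i}$. It acts irreducibly on $E_p$, and it is finite modulo scalars.

Call a sequence $e_n\in\Gamma$ \emph{fractional} if $2\epsilon(e_n,a)$ is bounded modulo $n$ for every $a\in\Gamma$. Write $e_n=\sum_i(\alpha_ia_i+\alpha'_ib_i)$ modulo $K$. The condition means that the numbers $2m_i\alpha_i$ and $2m_i\alpha_i'$ are bounded modulo $n$. Up to a phase, $W(e_n)$ is then a translation by a bounded vector, followed by multiplication by $\prod_iq^{\alpha_ij_i}$ with $\alpha_i\in\frac n{2m_i}\Z+O(1)$. So, along a subsequence, $W(e_n)$ converges to $1\otimes\widetilde W$ for some $\widetilde W\in\NN_p$. Since $n$ is prime to $D$, every element of $\NN_p$ is obtained in this way, up to a scalar.

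For an automorphism $\zeta$ of $(\Gamma,\epsilon)$, fix a unitary operator $R_\zeta$ on $L^2(\R^r)$ with $R_\zeta Y(a)R_\zeta^{-1}=Y(\zeta a)$. We take $R_1=1$.

\begin{lem}
\label{lem:unitary}
Let $U_n$ be unitary operators such that $U_nW(a)U_n^{-1}=s_n(a)W(\zeta a)$, where the scalars $s_n(a)$ satisfy
$$
s_n(a)\,p'^{\,\zeta a}=p^a+O(\tfrac1n)\qquad\text{for every }a\in\Gamma .
$$
Then a subsequence of $U_n$ converges to an operator $R_\zeta\otimes\widetilde U\colon\HH_p\to\HH_{p'}$. Up to a scalar, the unitary map $\widetilde U\colon E_p\to E_{p'}$ belongs to a finite set that depends only on $p$ and $p'$.
\end{lem}

\begin{proof}
The operators $U_n$ send sequences concentrated at $p$ to sequences concentrated at $p'$, and their inverses do the converse. By Lemma~\ref{lem:compact} and a diagonal argument, a subsequence converges to a unitary operator $U$. By (\ref{eqn:weyl}), $U$ conjugates $\E^{2\pi\I sY(a)}\otimes1$ to $\E^{2\pi\I sY(\zeta a)}\otimes1$. The Schr\"odinger representation is irreducible, so $U=R_\zeta\otimes\widetilde U$.

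Since $\zeta$ preserves the class of fractional sequences, $\widetilde U\NN_p\widetilde U^{-1}=\NN_{p'}$. Each of our generators of $\NN_p$ has a power that is a scalar, so it has only finitely many possible images in $\NN_{p'}$. By Schur's Lemma, these images determine $\widetilde U$ up to a scalar.
\end{proof}

\section{The asymptotics of the intertwiner}
\label{sect:main}

Set $\widehat\psi_t=\E^{-nv_3/4\pi}\psi_t$. By Lemma~\ref{lem:geometry}(1),
$$
B_n:=\E^{-n\vv/4\pi}\Lambda_n=\widehat\psi_1\widehat\psi_2\cdots\widehat\psi_T\,G .
$$
These operators are uniformly bounded, by Lemma~\ref{lem:dilog}.

\subsection{The limit operator}

Consider the operator on $L^2(\R^r)$
$$
\GG=g\big(Y(c_1)\big)\,g\big(Y(c_2)\big)\cdots g\big(Y(c_T)\big)\,R_\gamma .
$$

\begin{prop}
\label{prop:limit}
There is a finite set $\mathcal F$ of invertible operators on $E_{p_0}$ with the following property. Every sequence $n\to\infty$ has a subsequence along which $B_n$ converges on $\HH_{p_0}$ to $\GG\otimes\widetilde B$, where $\widetilde B$ is a nonzero multiple of an element of $\mathcal F$.
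\end{prop}

\begin{proof}
We pass to subsequences freely. By (\ref{eqn:G}) and Lemma~\ref{lem:unitary}, $G$ converges to an operator $R_\gamma\otimes\widetilde G\colon\HH_{p_0}\to\HH_{p_T}$.

Fix $t$, and write $c=c_t$ and $l_n=\lfloor n/12\rfloor$. For $|j-j_n|<n/2$,
\begin{align*}
\E^{\pi\I j/6}&=\alpha'_n\,q^{l_nj}\big(1+O(\tfrac{|j-j_n|}n)\big),\\
(-1)^j&=\E^{-\pi\I j_n/n}\,q^{j(n+1)/2}\big(1+O(\tfrac{|j-j_n|}n)\big),
\end{align*}
where $|\alpha_n'|=1$. Lemma~\ref{lem:dilog} therefore gives, in operator norm,
$$
\widehat\psi_t=\alpha_n\alpha_n'\,W(l_nc)\left(\frac{1+\kappa}2+\frac{1-\kappa}2\,S_n\right)Q_n+O(n^{-1/2}).
$$
Here $S_n=\E^{-\pi\I j_n/n}W(\frac{n+1}2c)$, and $Q_n$ acts by $g_n\big((j-j_n)/\sqrt n\big)$ on the $q^j$--eigenspace of $W(c)$. We take the limit of each factor, starting from $\HH_{p_t}$. Note that $q^{j_n}=\omega+O(\frac1n)$, and that $p_t^c=p_{t-1}^c=\omega$.

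Expand $Q_n$ as a Fourier series in $q^{-j_n}W(c)$. By (\ref{eqn:weyl}) and Fourier inversion, $Q_n$ converges to $g(Y(c))\otimes1$.

The sequence $\frac{n+1}2c$ is fractional, and $S_n^2=q^{-j_n}W(c)$ converges to $1$. So $S_n$ converges to $1\otimes\widetilde S$ for one of the finitely many involutions $\widetilde S\in\NN_{p_t}$. The operator $\frac{1+\kappa}2+\frac{1-\kappa}2\widetilde S$ has its eigenvalues in $\{1,\kappa\}$. It is thus invertible, and it belongs to a finite set.

Finally, $W(l_nc)$ conjugates $W(a)$ to $q^{2l_n\epsilon(c,a)}W(a)$, and
$$
q^{2l_n\epsilon(c,a)}=\E^{-\frac{\pi\I}3\epsilon(a,c)}+O(\tfrac1n).
$$
By (\ref{eqn:p}), Lemma~\ref{lem:unitary} applies to $W(l_nc)$ with $\zeta=1$, $p=p_t$ and $p'=p_{t-1}$.

Hence $\widehat\psi_t$ converges to $g(Y(c_t))\otimes\widetilde\psi_t\colon\HH_{p_t}\to\HH_{p_{t-1}}$, where $\widetilde\psi_t$ is invertible and lies in a finite set up to a nonzero scalar. Multiplying these limits proves the statement.
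\end{proof}

\subsection{Uniform compactness}

Proposition~\ref{prop:limit} only concerns vectors near $p_0$. We now show that no other vector contributes to the top of the spectrum. Let $k_0$ be as in Lemma~\ref{lem:geometry}.

\begin{prop}
\label{prop:compact}
\begin{enumerate}
\item If $w_n$ is bounded, then $B_n^{k_0}w_n$ is concentrated at $p_0$.
\item List the eigenvalues $z_1,z_2,\dots$ of $B_n$ with multiplicities, by decreasing modulus. Then $|z_i|\leq C\,i^{-2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $M\geq1$. Lemma~\ref{lem:dilog} shows that
\begin{equation}
\label{eqn:gain}
\big\|N_{p_{t-1}}(c_t)^M\,\widehat\psi_t\big\|\leq C_M .
\end{equation}
For $a\in\Gamma$, the operator
$$
W(lc_t)^{-1}N_{p_{t-1}}(a)\,W(lc_t)=\sqrt n\,\big|q^{2l\epsilon(a,c_t)}W(a)-p_{t-1}^a\big|
$$
is a function of $W(a)$. By (\ref{eqn:p}), it is at most $N_{p_t}(a)+Cd_l/\sqrt n$. Since $\widehat\psi_t=\sum_lf_lW(lc_t)$, Corollary~\ref{cor:fourier} gives
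\begin{equation}
\label{eqn:transport}
\big\|N_{p_{t-1}}(a)^M\,\widehat\psi_tw\big\|\leq C_M\big(\|N_{p_t}(a)^Mw\|+\|w\|\big).
\end{equation}
Similarly, (\ref{eqn:G}) gives
\begin{equation}
\label{eqn:transportG}
\big\|N_{p_T}(\gamma a)^M\,Gw\big\|\leq C_M\big(\|N_{p_0}(a)^Mw\|+\|w\|\big).
\end{equation}
Let $a=\gamma^ic_t$ with $0\leq i<k_0$. Use (\ref{eqn:transport}) and (\ref{eqn:transportG}) to move $N(a)^M$ to the right through $i$ copies of $B_n$, and then through $\widehat\psi_1\cdots\widehat\psi_{t-1}$. At this point (\ref{eqn:gain}) applies, and we obtain
$$
\big\|N_{p_0}(a)^MB_n^{k_0}\big\|\leq C_M .
$$
These vectors $a$ span $\Gamma$, so the case $M=1$ proves (1).

For $0<s\leq1$, let $Z\subset\V_n$ be spanned by the left singular vectors of $B_n^{k_0}$ with singular value at least $s$. Each $w\in Z$ is the image of a vector of norm at most $\|w\|/s$, so $\|N_{p_0}(a)^Mw\|\leq C_Ms^{-1}\|w\|$. H\"older's inequality gives
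$$
\|N_{p_0}(a)w\|\leq C_M\,s^{-1/M}\|w\|
$$
for our spanning vectors $a$, and (\ref{eqn:triangle}) extends this to the $a_i$ and $b_i$. By Lemma~\ref{lem:compact}, $\dim Z\leq C_Ms^{-2r/M}$. The singular values of $B_n^{k_0}$ therefore satisfy $s_i\leq C_M\,i^{-M/2r}$.

Weyl's inequality $|z_1\cdots z_i|^{k_0}\leq s_1\cdots s_i$ now gives $|z_i|^{k_0}\leq C_M\,i^{-M/2r}$. Take $M=4rk_0$.
\end{proof}

\begin{prop}
\label{prop:spectra}
Suppose that $B_n$ converges to $B$ on $\HH_{p_0}$ along a subsequence. Then $B^{k_0}$ is compact and, along this subsequence, the eigenvalues of $B_n$ converge to those of $B$ in $\C-\{0\}$, with algebraic multiplicities.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:compact}(1) and Lemma~\ref{lem:compact},
\begin{itemize}
\item[$(*)$] $B_n^{k_0}$ sends bounded sequences to sequences that have convergent subsequences.
\end{itemize}
A diagonal argument then shows that $B^{k_0}$ is compact.

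Let $L\subset\C-\{0\}$ be a compact set that contains no eigenvalue of $B$. We claim that $(z-B_n)^{-1}$ exists and is uniformly bounded for $z\in L$ and $n$ large. Otherwise, there are $u_n\in L$ converging to some $u$, and unit vectors $w_n$, with $\|(u_n-B_n)w_n\|\to0$. Then $\|u_n^{k_0}w_n-B_n^{k_0}w_n\|\to0$. By $(*)$, a subsequence of $w_n$ converges to a unit vector $w$ with $Bw=uw$, which is impossible.

It follows that $(z-B_n)^{-1}$ converges to $(z-B)^{-1}$ for $z\in L$. Consider a small circle around a nonzero eigenvalue of $B$. The corresponding spectral projections $P_n$ of $B_n$ converge to the spectral projection $P$ of $B$, so $\operatorname{rank}P_n\geq\operatorname{rank}P$ for large $n$.

Suppose that this inequality is strict infinitely often. Choose vectors converging to a basis of the image of $P$, and unit vectors $w_n$ orthogonal to them in the image of $P_n$. We have
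$$
w_n=B_n^{k_0}\,\frac1{2\pi\I}\oint z^{-k_0}(z-B_n)^{-1}w_n\,dz .
$$
By $(*)$, a subsequence converges to a unit vector. This vector lies in the image of $P$ and is orthogonal to it, a contradiction.
\end{proof}

\subsection{The spectrum of the Gaussian operator}

The operator $\GG$ preserves the Schwartz space. By (\ref{eqn:CCR}),
$$
Y(a)\,g\big(Y(c_t)\big)=g\big(Y(c_t)\big)\,Y(A_ta),\qquad\text{where }A_ta=a+\E^{2\pi\I/3}\epsilon(a,c_t)\,c_t .
$$
Therefore $Y(a)\,\GG=\GG\,Y(Aa)$ for the symplectic automorphism
$$
A=\gamma^{-1}A_T\cdots A_1\qquad\text{of }(\Gamma/K)\otimes\C .
$$
Since $\omega/(1+\omega)=-\E^{2\pi\I/3}$, the map $A_t^{-1}$ is the transpose of the differential of $\mu_{c_t}$ at $p_{t-1}$, in logarithmic coordinates. So $A$ has the same eigenvalues as the differential of $\phi$ at $p_0$, acting on the characters with fixed peripheral eigenvalues.

\begin{lem}
\label{lem:gauss}
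The map $A$ has no eigenvalue of modulus $1$. Let $\lambda_1,\dots,\lambda_r$ be its eigenvalues of modulus greater than $1$, with multiplicities. There is an increasing sequence of finite-dimensional $\GG$--invariant subspaces $\mathcal P_m$ with dense union, and a number $\nu_0\neq0$, such that the eigenvalues of $\GG$ on $\mathcal P_m$ are the
$$
\nu_0\,\lambda_1^{-k_1}\cdots\lambda_r^{-k_r}\qquad\text{with }k_i\geq0\text{ and }\textstyle\sum_ik_i\leq m .
$$
\end{lem}

\begin{proof}
Consider the Hermitian form $h(a)=[Y(a),Y(a)^*]=-\frac\I\pi\epsilon(a,\bar a)$. It is preserved by $\gamma$, and
$$
h(A_ta)=h(a)-\tfrac{\sqrt3}\pi\,|\epsilon(a,c_t)|^2 .
$$
So $h(Aa)\leq h(a)$. If $h(A^{k_0}a)=h(a)$, then $a$ pairs trivially with all the $\gamma^ic_t$ with $i<k_0$, and $a=0$ by Lemma~\ref{lem:geometry}. In particular, no eigenvalue has modulus $1$.

The contracting subspace $\Sigma$ of $A$ is thus Lagrangian. For $a\neq0$ in $\Sigma$, we have $h(a)>\lim_kh(A^ka)=0$. Hence the operators $Y(a)$ with $a\in\Sigma$ annihilate a Gaussian function $F_0$ of the Schwartz space, unique up to a scalar. They also annihilate $\GG F_0$, because $A\Sigma=\Sigma$. So $\GG F_0=\nu_0F_0$, and $\nu_0\neq0$ because $\GG$ is injective.

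Let $\mathcal P_m$ consist of the products of $F_0$ with polynomials of degree at most $m$. Their union is dense. The space $\mathcal P_m$ is spanned by the vectors $Y(u_1)\cdots Y(u_k)F_0$ with $k\leq m$ and with the $u_i$ in the expanding subspace of $A$. Now
$$
\GG\,Y(u_1)\cdots Y(u_k)F_0=\nu_0\,Y(A^{-1}u_1)\cdots Y(A^{-1}u_k)F_0 .
$$
So $\GG$ acts on $\mathcal P_m/\mathcal P_{m-1}$ as $\nu_0$ times the $m$--th symmetric power of the restriction of $A^{-1}$ to the expanding subspace.
\end{proof}

\subsection{The main theorem}

\begin{thm}
\label{thm:main}
Let $\phi$ be a regular pseudo-Anosov diffeomorphism and let $d\geq2$. Let $\Lambda_n$ be the intertwiner associated to any periodic orbit and invariant puncture weights as in {\upshape\S\ref{sect:intertwiner}}, and let $\lambda_1,\dots,\lambda_r$ be as in Lemma~{\upshape\ref{lem:gauss}}.

There is a finite set $\mathcal F$ of invertible $D\times D$ matrices with the following property. Every sequence $n\to\infty$ has a subsequence for which there exists a nonzero multiple $\widetilde\Lambda$ of an element of $\mathcal F$, with eigenvalues $\nu_1,\dots,\nu_D$, such that along this subsequence:
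\begin{enumerate}
\item the eigenvalues of $\E^{-n\vv/4\pi}\Lambda_n$ converge in $\C-\{0\}$, with multiplicities, to the numbers
$$
\nu_s\,\lambda_1^{-k_1}\cdots\lambda_r^{-k_r}\qquad(1\leq s\leq D,\ k_i\geq0);
$$
\item for every $k\geq1$,
$$
\E^{-kn\vv/4\pi}\Tr\Lambda_n^k\ \longrightarrow\ \frac{\Tr\widetilde\Lambda^k}{\prod_{i=1}^r\big(1-\lambda_i^{-k}\big)} .
$$
\end{enumerate}
\end{thm}

\begin{proof}
Take a subsequence as in Proposition~\ref{prop:limit}, with limit $B=\GG\otimes\widetilde B$, and set $\widetilde\Lambda=\nu_0\widetilde B$.

A power of $B$ is compact, so the spectral projection of $B$ at a nonzero eigenvalue has finite rank. This projection preserves each subspace $\mathcal P_m\otimes E_{p_0}$. Since their union is dense, its image is contained in one of them. By Lemma~\ref{lem:gauss}, the nonzero eigenvalues of $B$, with algebraic multiplicities, are therefore the numbers listed in (1). Proposition~\ref{prop:spectra} now proves (1).

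By Proposition~\ref{prop:compact}(2), the series $\sum_iz_i^k=\Tr B_n^k$ converge uniformly in $n$. We can thus pass to the limit term by term, and summing the geometric series gives (2).
\end{proof}

\begin{cor}
\label{cor:main}
For the same data:
\begin{enumerate}
\item the spectral radius of $\Lambda_n$ lies between two positive constant multiples of $\E^{n\vv/4\pi}$ for all large $n$;
\item there is a set of integers $k\geq1$ with bounded gaps for which Conjecture~{\upshape\ref{con}} holds for $\phi^k$, namely
$$
\lim_{n\to\infty}\frac1n\log\left|\Tr\Lambda_n^k\right|=\frac{d^3-d}{6}\,\frac{\vol(M_{\phi^k})}{4\pi} .
$$
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, every subsequential limit of the spectral radius of $B_n$ is finite and positive. This proves (1).

Consider the finitely many numbers $\nu/|\nu|$, where $\nu$ is an eigenvalue of an element of $\mathcal F$. By recurrence in a compact torus, the integers $k$ for which their $k$--th powers all have positive real part form a set with bounded gaps. For such a $k$, we have $\Tr\widetilde\Lambda^k\neq0$ for every possible $\widetilde\Lambda$. Every subsequential limit of $\E^{-kn\vv/4\pi}|\Tr\Lambda_n^k|$ is then finite and positive. Since $\vol(M_{\phi^k})=k\vol(M_\phi)$, this proves (2).
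\end{proof}

The same argument proves the conjecture for $\phi$ itself whenever the matrices $\widetilde\Lambda$ that occur all have nonzero trace. When one of these traces vanishes, Theorem~\ref{thm:main} only says that $\Tr\Lambda_n$ is of smaller order along the corresponding subsequence.

\section{Afterword}

For $\phi=LR$ and $d=2$, we have $r=1$, $D=4$ and $\lambda_1=(5+\sqrt{21})/2$. The top of the spectrum consists of four geometric sequences of ratio $\lambda_1^{-1}$. The identity $1-\lambda_1^{-1}=\sqrt3\,\lambda_1^{-1/2}$ matches the factor $3^{-1/2}$ in the constants computed in \cite{BWY2}.

Theorem~\ref{thm:main} also explains why the growth rate does not depend on the invariant character. That character enters the representation only through the scalars $\E^{\xi_t(a)/n}$, which tend to $1$. The leading eigenvectors always concentrate at the point $p_0$, and the chosen character survives in the limit only through the matrix $\widetilde\Lambda$.

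Regularity was used to place the hyperbolic character on the compact torus of unitary points, exactly where each quantum dilogarithm is largest. This is why the elementary bound on the norm of $\Lambda_n$ already has the correct exponential order. For other pseudo-Anosov diffeomorphisms, this bound exceeds the expected spectral radius by an exponential factor. We expect the same ladders to appear there, but a proof would have to control cancellations that the present method never meets.

\end{document}
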